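\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\MI}{MI}

\title{Descent on the Nehari manifold and transversality of the separatrices of the H\'enon map and the standard map for all parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the first symmetric homoclinic points of the area-preserving H\'enon map are transversal for every parameter at which the map has a saddle. This settles conjectures of Devaney--Nitecki and of Devaney. We prove the same for the Chirikov standard map at every positive parameter. In both cases exactly two homoclinic orbits make a single excursion along a given separatrix loop. In lattice terms, the discrete nonlinear Schr\"odinger equation with an integer power has exactly two single-humped solutions at every frequency, the Frenkel--Kontorova and $\phi^4$ chains have exactly two monotone kinks at every coupling, and all of these are nondegenerate. The proof runs a gradient descent, on the Nehari manifold in the case of pulses, inside an invariant cone of binomial mixtures. On this cone the exponentially small force that pins a wave to the lattice is an integral of a nonnegative function. No small parameter and no computer assistance are used.
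\end{abstract}

\section{Introduction}\label{s1}

Let $\omega>0$, let $p\ge2$ be an integer, and put $\Delta u(n)=u(n+1)-2u(n)+u(n-1)$. We study the stationary discrete nonlinear Schr\"odinger equation
\begin{equation}\label{dnls}
-\Delta u+\omega u=u^p,\qquad u>0,\quad u\in\ell^2(\Z).
\end{equation}
Its solutions are the positive critical points of
\[
E(u)=\tfrac12\ip{(-\Delta+\omega)u}{u}-\tfrac1{p+1}\textstyle\sum_n|u(n)|^{p+1}.
\]
A solution is \emph{nondegenerate} if $L=E''(u)$ is invertible. Its Morse index $\MI(u)$ is the number of negative eigenvalues of $L$, and it is a \emph{$k$-saddle} if $\MI(u)=k$. A \emph{pulse} is a solution that is nondecreasing up to some site and nonincreasing afterwards.

For $p=2$, equation \eqref{dnls} describes homoclinic orbits of the area-preserving H\'enon map
\begin{equation}\label{henon}
F_A(X,Y)=(A-X^2-Y,\;X),\qquad A>-1 .
\end{equation}
Indeed, $F_A$ has a saddle at $X=Y=X_-:=-1-\sqrt{1+A}$, and $u=X-X_-$ satisfies the recurrence in \eqref{dnls} with $\omega=2\sqrt{1+A}$. A vector tangent to both the stable and the unstable manifold is the same thing as a solution of $Lh=0$ that decays in both directions. Hence a homoclinic orbit is transversal exactly when $u$ is nondegenerate. In the same way, the standard map
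\begin{equation}\label{standard}
S_\kappa(x,y)=(x+y+\kappa\sin x,\;y+\kappa\sin x),\qquad x\in\mathbb R/2\pi\Z,\quad\kappa>0,
\end{equation}
corresponds to the Frenkel--Kontorova equation $\Delta x=\kappa\sin x$.

Devaney and Nitecki \cite{DN} conjectured that $F_A$ has a transversal homoclinic point for every $A>-1$; see the account in \cite{KS}. Devaney \cite{De} constructed a symmetric homoclinic point for all these $A$ and conjectured that it is transversal; see \cite{Br}. Transversality was obtained in explicit parameter ranges by Fontich \cite{Fo} and by Brown \cite{Br}. Kirchgraber and Stoffer \cite{KS} reached $A\ge-0.866$ with computer assistance. As $A\downarrow-1$ the splitting is exponentially small, and Gelfreich and Sauzin \cite{GS} proved that its leading coefficient does not vanish. For the standard map, Lazutkin \cite{La} derived the exponentially small asymptotics as $\kappa\downarrow0$, and Gelfreich \cite{Ge} completed the proof. Large $\kappa$ is covered by \cite{AA,Fo}. Analyticity prevents the separatrices from coinciding \cite{Us}, and a topological crossing already produces horseshoes \cite{BW}. These two facts, however, neither exclude a tangency at the first intersection nor count the intersections. To our knowledge, transversality at the first intersection for \emph{all} parameters has remained open for both maps.

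The lattice literature has the same gap. Site-centred and bond-centred solutions of the discrete nonlinear Schr\"odinger equation exist \cite{QX}. They are well understood near the anti-continuum limit \cite{MA}, and near the continuum limit their energy difference, the Peierls--Nabarro barrier, is known to be exponentially small \cite{JW}. One expects that at every coupling both are nondegenerate and that there is no third pulse. The difficulty is that an eigenvalue of $L$ is exponentially small in the continuum limit, so its sign cannot be read off from ordinary estimates.

Our starting point is the work of Chen, Liu, Xie and Yi \cite{CLXY}. They identify nondegenerate 1-saddles with strict local minimizers on the Nehari manifold
\begin{equation}\label{nehari}
\N=\{u\ne0:\ \ip{E'(u)}{u}=0\},
\end{equation}
and they reach these points by a globally convergent descent in which each gradient step is followed by a rescaling onto $\N$. We use such a descent as a method of proof. Any closed property preserved by a step passes to the limit, and so becomes a property of the saddle. The paper makes three contributions.

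(i) We find a cone $\C$ of sequences, generated by centred binomial distributions, that is preserved by the descent. On $\C$, the functional that measures the failure of continuous translation invariance has a sign.

(ii) We deduce that \eqref{dnls} has exactly two pulses, a nondegenerate 1-saddle and a nondegenerate 2-saddle (Theorem~\ref{main}). This proves the two conjectures on the H\'enon map (Corollary~\ref{corH}).

(iii) We adapt the cone to kinks and obtain the corresponding result for the standard map at every $\kappa>0$ (Theorem~\ref{mainK} and Corollary~\ref{corS}).

Several ingredients have precedents. Positivity on the Fourier side was used for the spectral theory of solitary waves by Albert \cite{Al}. Sign arguments show that the limiting splitting constants are nonzero in \cite{Su,GS}. Aliasing as the source of lattice effects appears in \cite{BF}. The concavity argument of Lemma~\ref{arc} is close to Brown's curvature lemma \cite{Br}. Sweeping out an order interval by an orbit that leaves an unstable equilibrium is familiar from monotone dynamics \cite{DH}.

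Section~\ref{s2} introduces the cone and the sign inequality. Section~\ref{s3} studies the descent. Section~\ref{s4} classifies the pulses, and Section~\ref{s5} treats the standard map. Section~\ref{s6} contains final remarks, and three technical proofs are given in the appendices.

\medskip\noindent\textbf{Notations.}
Products of sequences are pointwise, $*$ is convolution, and $\ip\cdot\cdot$ is the $\ell^2$ inner product. We write $\hat u(\xi)=\sum_nu(n)e^{in\xi}$ for $|\xi|<\pi$. The two lattice reflections are $\sigma_0(n)=-n$ and $\sigma_1(n)=1-n$. A sequence is $\sigma_j$-even or $\sigma_j$-odd if $u\circ\sigma_j=u$ or $u\circ\sigma_j=-u$. Congruences are modulo $2$, and $\varepsilon_m\in\{0,1\}$ is the parity of $m$.

\section{The binomial cone and an aliasing inequality}\label{s2}

\subsection{The cone}
For $m\ge0$ put
\[
y_m(n)=2n-\varepsilon_m,\qquad \beta_m(n)=2^{-m}\binom{m}{(m+y_m(n))/2}.
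\]
Thus $\beta_m$ is a binomial distribution, centred at $0$ for even $m$ and at $\frac12$ for odd $m$. The $\beta_m$ form a basis of the finitely supported sequences, and
\begin{equation}\label{hatb}
\hat\beta_m(\xi)=e^{i\varepsilon_m\xi/2}\cos^m(\xi/2),\qquad \beta_2*\beta_m=\beta_{m+2},\qquad \|\beta_m\|_\infty=O(m^{-1/2}).
\end{equation}
The ratios of neighbouring binomial coefficients give, for $m\ge1$,
\begin{equation}\label{id1}
\beta_{m-1}(-n)=\Big(1-\frac{y_m(n)}m\Big)\beta_m(n),\qquad
\beta_{m-1}(1-n)=\Big(1+\frac{y_m(n)}m\Big)\beta_m(n),
\end{equation}
and, for $m\ge0$,
\begin{equation}\label{id2}
(m+(-1)^my_m)\beta_m=m\beta_{m-1},\qquad (m^2-y_m^2)\beta_m=m(m-1)\beta_{m-2}.
\end{equation}
Terms with a negative index have coefficient zero. By \eqref{id1}, if $m\not\equiv j$, then the $\sigma_j$-even part of $\beta_m$ is $\beta_{m+1}$, and its $\sigma_j$-odd part is
\begin{equation}\label{psi}
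\psi_m:=\beta_m-\beta_{m+1}=\frac{(-1)^jy_j\beta_{m+1}}{m+1},\qquad
\hat\psi_m=(-1)^j\,i\,e^{ij\xi/2}\cos^m(\xi/2)\sin(\xi/2).
\end{equation}
Define
\[
\C=\Big\{\sum_{m\ge0}\alpha_m\beta_m:\ \alpha_m\ge0,\ \sum_m\alpha_m<\infty\Big\}.
\]
Let $\C^j$ be the subcone in which only indices $m\equiv j$ occur, and $\C_{\le M}$ the subcone in which only indices $m\le M$ occur.

\begin{lemma}\label{basic}
Let $v\in\C\setminus\{0\}$.
\begin{enumerate}
\item[(i)] We have $v(0)\ge v(1)\ge v(-1)\ge v(2)\ge v(-2)\ge\dots\ge0$.
\item[(ii)] For $0<\xi<\pi$, we have $\hat v(\xi)\neq0$ and $0\le\arg\hat v(\xi)\le\xi/2$. If $v\in\C^j$, then $\arg\hat v=j\xi/2$. If $v\notin\C^0\cup\C^1$, then both inequalities are strict. In particular, $\C^j$ is the set of $\sigma_j$-even elements of $\C$.
\item[(iii)] A pointwise limit of an $\ell^1$-bounded sequence in $\C$ belongs to $\C$.
\item[(iv)] The operator $K=(-\Delta+\omega)^{-1}$ preserves $\C$ and $\C^j$. Moreover, $Kv$ is positive, and it is strictly increasing on $\{n\le0\}$.
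\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) holds for each $\beta_m$, and (ii) follows from \eqref{hatb}. For (iii), note that $\|v\|_1=\sum\alpha_m$, pass to a subsequence along which every $\alpha_m$ converges, and use $\|\beta_m\|_\infty\to0$. For (iv), the identity $\Delta v=4(\beta_2*v-v)$ gives
\[
K\beta_m=\sum_{i\ge0}4^i(\omega+4)^{-i-1}\beta_{m+2i}.\qedhere
\]
\end{proof}

The main property of $\C$ is that it is closed under multiplication.

\begin{lemma}\label{prod}
If $m\le M$, then $\beta_m\beta_M\in\C_{\le m}$. If $v,w\in\C$, then $\C$ contains $vw$ and the two sequences
\[
n\mapsto v(-n)+v(1-n),\qquad n\mapsto v(-n)w(1-n)+v(1-n)w(-n).
\]
\end{lemma}

\begin{proof}
Let $M,M'\ge m$ and $z=(-1)^my_m$. Then $(-1)^my_M=z-d$ and $(-1)^my_{M'}=z-d'$, where $d=\varepsilon_{M-m}$ and $d'=\varepsilon_{M'-m}$. Hence
\[
MM'-y_My_{M'}=(m^2-z^2)+(d+d')(m+z)+\big[MM'-(m+d)(m+d')\big].
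\]
The bracket is a nonnegative constant. By \eqref{id2}, it follows that
\begin{equation}\label{quad}
(MM'-y_My_{M'})\,\C_{\le m}\subset\C_{\le m}\qquad\text{whenever }M,M'\ge m .
\end{equation}
Iterating the second identity in \eqref{id2} gives
\[
\beta_M=C_r\,\beta_{M+2r}\prod_{i=1}^r\big((M+2i)^2-y_{M+2i}^2\big),\qquad C_r>0 .
\]
By \eqref{quad}, $\beta_m\beta_M=w_r\,\beta_{M+2r}/\beta_{M+2r}(0)$ with $w_r\in\C_{\le m}$. As $r\to\infty$, the ratio $\beta_{M+2r}/\beta_{M+2r}(0)$ tends to $1$ pointwise. So $w_r\to\beta_m\beta_M$, and the finitely generated cone $\C_{\le m}$ is closed. This proves the first assertion, and $vw\in\C$ follows by bilinearity.

For the other two sequences it suffices to take $v=\beta_{M-1}$ and $w=\beta_{M'-1}$ with $M\le M'$. By \eqref{id1} they equal $2\beta_M$ and $2\beta_{M'}\beta_M\big(1-y_My_{M'}/(MM')\big)$. The latter lies in $\C$ by \eqref{quad} and the first assertion.
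\end{proof}

\begin{remark}
For $m\equiv M$, the first assertion is a form of the classical Pfaff--Saalsch\"utz summation. It is also related to the theorem of Garloff and Wagner \cite{GW} on Hadamard products of stable polynomials. We do not use either result.
\end{remark}

\subsection{The aliasing inequality}
Let $D$ be the band-limited derivative, defined by $\widehat{Du}(\xi)=-i\xi\hat u(\xi)$ for $|\xi|<\pi$. It is a real, bounded, antisymmetric operator on $\ell^2$. It commutes with $\Delta$ and anticommutes with both reflections. It does not obey the Leibniz rule, and the defect is the symmetric trilinear form
\[
\Theta(u,v,w)=\ip{Du}{vw}+\ip{Dv}{uw}+\ip{Dw}{uv}.
\]
Let $\Omega=\{(\xi_1,\xi_2,\xi_3)\in(0,\pi)^3:\xi_1+\xi_2+\xi_3=2\pi\}$, with the measure $d\xi_1d\xi_2$. In integrals over $\Omega$, the $i$th factor is always evaluated at $\xi_i$.

We record an elementary fact. Suppose that $f_1,f_2,f_3$ are nowhere zero on $(0,\pi)$ and that $0\le\arg f_i(\xi)\le\xi/2$. On $\Omega$ the argument of $f_1f_2f_3$ then lies in $[0,\pi]$, so
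\begin{equation}\label{sector}
\im(f_1f_2f_3)\ge0,\quad\text{with strict inequality if }0<\arg f_1<\xi_1/2 .
\end{equation}
If, for some $j\in\{0,1\}$, we have $\arg f_1=(1-j)\xi/2$ and $\arg f_2=\arg f_3=j\xi/2$, then
\begin{equation}\label{edge}
\im(f_1f_2f_3)=\sin(\xi_1/2)\,|f_1f_2f_3| .
\end{equation}

\begin{lemma}\label{alias}
For real $u,v,w\in\ell^1$,
\begin{equation}\label{Theta}
\Theta(u,v,w)=\frac1\pi\im\int_\Omega\hat u\,\hat v\,\hat w .
\end{equation}
In particular, $\Theta\ge0$ on $\C^3$. Moreover, for $v\in\C$ the functional $\A_p(v)=\ip{v^p}{Dv}$ satisfies
\begin{equation}\label{Ap}
(p+1)\A_p(v)\ge\Theta(v,v,v^{p-1})\ge0,
\end{equation}
and the last inequality is strict unless $v\in\C^0\cup\C^1$.
\end{lemma}

\begin{proof}
By Parseval's formula, $\Theta$ is $(2\pi)^{-2}$ times the integral of $-i(\xi_1+\xi_2+\xi_3)\hat u\hat v\hat w$ over the triples in $(-\pi,\pi)^3$ whose sum lies in $2\pi\Z$. Triples with sum $0$ contribute nothing. Those with sum $\pm2\pi$ form $\pm\Omega$ and give complex conjugate contributions. This proves \eqref{Theta}. Positivity on $\C^3$ follows from Lemma~\ref{basic}(ii) and \eqref{sector}.

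Put $e_i=\ip{D(v^i)}{v^{p+1-i}}$. Then $e_{p+1-i}=-e_i$ and $\Theta(v^i,v,v^{p-i})=e_i+e_1-e_{i+1}$. Summing over $i$ gives
\[
(p+1)\A_p(v)=\sum_{i=1}^{p-1}\Theta(v^i,v,v^{p-i}).
\]
Every term is nonnegative by Lemma~\ref{prod}. Strictness follows from Lemma~\ref{basic}(ii) and \eqref{sector}.
\end{proof}

\section{Descent on the Nehari manifold}\label{s3}

\subsection{The iteration and its convergence}
Let $H=-\Delta+\omega$, $K=H^{-1}$ and $(u,v)_H=\ip{Hu}v$. The operator $K$ is convolution with $K(n)=C\lambda^{|n|}$, where $C>0$, $0<\lambda<1$ and $\lambda+\lambda^{-1}=2+\omega$. For $u\ge0$, the $H$-gradient of $E$ is $u-Ku^p$. The ray through $v\neq0$ meets $\N$ at $\rho(v)v$, where $\rho(v)^{p-1}=\|v\|_H^2/\|v\|_{p+1}^{p+1}$. A unit gradient step followed by the Nehari retraction is therefore
\begin{equation}\label{iter}
u_{k+1}=\rho_k\,Ku_k^p,\qquad\rho_k=\rho(Ku_k^p).
\end{equation}
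Up to normalization this is Petviashvili's iteration \cite{Pe}. The scheme of \cite{CLXY} uses the tangential gradient and a line search. We need the present variant because it preserves $\C$, so we include the short convergence proof.

\begin{lemma}\label{descent}
Let $u_0\in\C\cap\N$. Then $u_k\in\C$ for all $k$, $\rho_k\to1$, and $\{u_k\}$ is precompact in $\ell^2$. Every accumulation point is a pulse and belongs to $\C^0\cup\C^1$.
\end{lemma}

\begin{proof}
The cone is invariant by Lemmas~\ref{basic} and~\ref{prod}. Let $J(u)=\|u\|_H/\|u\|_{p+1}$, so that $J\ge\sqrt\omega$. Put
\[
m_k=\|u_k\|_H^2=\|u_k\|_{p+1}^{p+1}=J(u_k)^{2(p+1)/(p-1)},\qquad v=Ku_k^p,\qquad r_k=\|v-u_k\|_H .
\]
Since $(u_k,v)_H=m_k$, we have $\|v\|_H^2=m_k+r_k^2$. H\"older's inequality gives $\|v\|_H^2=\ip{u_k^p}v\le m_k^{p/(p+1)}\|v\|_{p+1}$. Hence
\[
J(u_{k+1})^2=J(v)^2\le\frac{J(u_k)^2}{1+r_k^2/m_k}.
\]
So $m_k$ decreases to a positive limit, $r_k\to0$, and consequently $\rho_k\to1$.

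By Lemma~\ref{basic}(i), $u_k(n)\le C(1+|n|)^{-1/2}$. As $p\ge2$, the sequence $\{u_k^p\}$ is bounded in $\ell^1$ and precompact in $\ell^2$. The same then holds for $\{u_{k+1}\}$. Any accumulation point $u$ satisfies $u=Ku^p\ne0$ and lies in $\C$ by Lemma~\ref{basic}(iii), so it is a pulse. Finally, $\A_p(u)=\ip{Hu}{Du}=0$, and Lemma~\ref{alias} gives $u\in\C^0\cup\C^1$.
\end{proof}

Starting from multiples of $\beta_0$ and $\beta_1$, we obtain pulses
\begin{equation}\label{ab}
a\in\C^0,\qquad b\in\C^1 ,
\end{equation}
which we fix from now on.

\subsection{The sign of the translation eigenvalue}
At a solution $u$ we have $L=H-pu^{p-1}=H(1-\mathcal M)$, where $\mathcal Mh=K(pu^{p-1}h)$. The operator $\mathcal M$ is compact, self-adjoint and nonnegative with respect to $(\cdot,\cdot)_H$.

\begin{lemma}\label{mu}
Let $u\in\C^j$ solve \eqref{dnls}, and let $\mu$ be the largest eigenvalue of $\mathcal M$ on $\sigma_j$-odd sequences. Then $\mu<1$ if $j=0$, and $\mu>1$ if $j=1$.
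\end{lemma}

\begin{proof}
Let $m\not\equiv j$. Apply \eqref{Ap} to $u+\eta\beta_m$ with $\eta\ge0$. Both sides vanish at $\eta=0$, so their derivatives there satisfy
\[
(p+1)\A_p'(u)\beta_m\ge2\Theta(\beta_m,u,u^{p-1})+(p-1)\Theta(u,u,u^{p-2}\beta_m)\ge2\Theta(\beta_m,u,u^{p-1}).
\]
Since $u^p=Hu$, we have
\[
\A_p'(u)h=\ip{pu^{p-1}h}{Du}+\ip{Hu}{Dh}=-\ip{Lh}{Du}.
\]
As $Du$ is $\sigma_j$-odd, only the odd part $\psi_m$ of $\beta_m$ contributes. By \eqref{psi}, \eqref{edge} and \eqref{Theta},
\begin{equation}\label{lin}
-(p+1)\ip{L\phi}{Du}\ge\frac2\pi\int_\Omega|\hat\phi|\,|\hat u|\,|\widehat{u^{p-1}}|
\end{equation}
holds for $\phi=\psi_m$. On $(0,\pi)$, all $\hat\psi_m$ with $m\not\equiv j$ have the same phase $(-1)^jie^{ij\xi/2}$. So \eqref{lin} extends to the $\ell^2$-closed cone $\mathcal O$ generated by these $\psi_m$.

The cone $\mathcal O$ is the closure of the set of $\sigma_j$-odd parts of elements of $\C$. It is invariant under $\mathcal M$, because $\mathcal M$ preserves $\C$ and commutes with $\sigma_j$. Its span is dense in the odd subspace, so some $h\in\mathcal O$ has a nonzero projection $\phi$ on the eigenspace of $\mu$. Then $\phi=\lim_k\mu^{-k}\mathcal M^kh\in\mathcal O$ and $L\phi=(1-\mu)H\phi$. For this $\phi$, the right side of \eqref{lin} is positive. On the other hand,
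\[
\ip{H\phi}{Du}=-\frac{(-1)^j}\pi\int_0^\pi(\omega+2-2\cos\xi)\,\xi\,|\hat\phi|\,|\hat u|\,d\xi .
\]
Therefore $(-1)^j(1-\mu)>0$.
\end{proof}

The next lemma will show that the descent does not converge to an unstable solution from one side.

\begin{lemma}\label{repel}
Let $I\subset\Z$, and let $P$ be a bounded symmetric operator on $\ell^2(I)$ with positive entries. Let $V>0$ tend to $0$ at infinity, and suppose that $h\mapsto P(Vh)$ has an eigenvalue greater than $1$. Suppose that $V_k>0$, that $V_k\to V$ pointwise, and that
\[
z_{k+1}=P(V_kz_k),\qquad z_0\ge0,\quad z_0\ne0 .
\]
Then $z_k$ does not tend to $0$ pointwise.
\end{lemma}

\begin{proof}
The operator $V^{1/2}PV^{1/2}$ is compact and self-adjoint. Hence there is a finite set $\Lambda\subset I$ on which the matrix $(P(n,n')V(n'))_{n,n'\in\Lambda}$ has spectral radius $r>1$. Let $l>0$ be its left Perron vector, and fix $r'\in(1,r)$. We have $z_k>0$ for $k\ge1$. For large $k$,
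\[
\sum_{n\in\Lambda}l(n)z_{k+1}(n)\ge r'\sum_{n\in\Lambda}l(n)z_k(n).\qedhere
\]
\end{proof}

\section{Classification of pulses}\label{s4}

\subsection{Main results}

\begin{theorem}\label{main}
Let $\omega>0$ and let $p\ge2$ be an integer.
\begin{enumerate}
\item[(a)] The site-centred pulse $a$ and the bond-centred pulse $b$ in \eqref{ab} are nondegenerate, with $\MI(a)=1$ and $\MI(b)=2$.
\item[(b)] Every pulse is a translate of $a$ or of $b$.
\item[(c)] The translates of $a$ are the only positive 1-saddles of $E$. The translates of $\pm a$ are the only minimizers of $E$ on $\N$. In particular, $E(a)<E(b)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corH}
Let $A>-1$, and consider the branch of the unstable manifold of the saddle $(X_-,X_-)$ of $F_A$ that starts into $\{X>X_-\}$. Its first intersections with the two symmetry curves $\{X=Y\}$ and $\{2Y=A-X^2\}$ are transversal homoclinic points. Their orbits are the only homoclinic orbits of this saddle along which $X$ first increases and then decreases.
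\end{corollary}

We need one geometric lemma, which is proved in Appendix~\ref{appA}. It is stated so that it also applies in Section~\ref{s5}.

\begin{lemma}\label{arc}
Let $g$ be real analytic on $\mathbb R$, with $g(0)=0$, $g'(0)>2$, and $g'$ strictly decreasing on $[0,v^*]$. Call $v$ \emph{admissible} if it is positive near $-\infty$, tends to $0$ there, and solves
\[
v(n+1)+v(n-1)=g(v(n)),\qquad n\in\Z .
\]
Let $v$ be admissible and strictly increasing on $\{n\le0\}$, with $v(0)\le v(1)$ and $v(0)\le v^*$.
\begin{enumerate}
\item[(i)] The arc of the unstable manifold of $(x,y)\mapsto(y,g(y)-x)$ from the origin to $(v(0),v(1))$ is the graph of a strictly concave function $\Gamma$.
\item[(ii)] The operator $-\Delta+g'(v)-2$ is positive definite on $\ell^2$ sequences supported in $\{n\le-1\}$.
\item[(iii)] If $u$ is admissible and is not a translate of $v$, then there is $l\in\Z$ such that
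\[
v(n-1)<u(l+n)<v(n)\quad\text{for all }n\le0,\qquad\text{and}\qquad u(l+1)>v(0).
\]
\end{enumerate}
\end{lemma}

For \eqref{dnls} we take $g(v)=(2+\omega)v-v^p$ and $v^*=b(0)$. By Lemma~\ref{basic}(iv), the lemma applies to $v=b$.

\subsection{Proof of Theorem~\ref{main}}

\subsubsection{Nondegeneracy}
The operator $L$ is a compact perturbation of $H$. If it is positive definite on a subspace of codimension $d$, then $\MI(u)+\dim\ker L\le d$. Also, every solution $u$ satisfies $\ip{Lu}u=-(p-1)\|u\|_{p+1}^{p+1}<0$.

By Lemma~\ref{mu}, the operator $L$ at $a$ is positive definite on $\sigma_0$-odd sequences. By odd extension, it is positive definite on sequences supported in $\{n\ge1\}$, and likewise in $\{n\le-1\}$. These two sets are not adjacent, so $L$ is positive definite on $\{h:h(0)=0\}$. Hence $\MI(a)=1$ and $\ker L=0$.

By Lemma~\ref{arc}(ii) and symmetry, the operator $L$ at $b$ is positive definite on $\{h:h(0)=h(1)=0\}$. It has the $\sigma_1$-even negative direction $b$, and Lemma~\ref{mu} gives a $\sigma_1$-odd negative direction. Hence $\MI(b)=2$ and $\ker L=0$. This proves (a).

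\subsubsection{Exclusion of other pulses}
Let $u$ be a pulse that is not a translate of $b$.

\emph{Step 1: comparison with $b$.} Apply Lemma~\ref{arc}(iii) to $u$ and to its reflection, and use that $u$ has a single hump. After a translation, there is $l'\ge1$ such that
\begin{gather*}
b(n)<u(n)<b(n+1)\quad(n\le-1),\qquad u(n)>b(0)\quad(0\le n<l'),\\
b(2+i)<u(l'+i)<b(1+i)\quad(i\ge0).
\end{gather*}
The Wronskian $\mathcal W(n)=u(n)b(n+1)-u(n+1)b(n)$ vanishes at $\pm\infty$ and satisfies
\begin{equation}\label{wr}
\mathcal W(n)-\mathcal W(n-1)=u(n)b(n)\big(u(n)^{p-1}-b(n)^{p-1}\big).
\end{equation}
If $l'\ge2$, then $u>b$ everywhere, which contradicts \eqref{wr}. So $l'=1$. Thus $u>b$ for $n\le0$ and $u<b$ for $n\ge1$, and \eqref{wr} gives $\mathcal W>0$. In other words, $b/u$ is strictly increasing.

The site $0$ is the only one at which $u\ge b(0)$. The same argument therefore applies to $\tilde u=u\circ\sigma_0$ without a further translation, and $b/\tilde u$ is strictly increasing. It also follows that $u$ has a unique maximum. Hence $b$ is the only $\sigma_1$-even pulse.

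\emph{Step 2: descent from $b$.} For small $\eta>0$, the sequence $b+\eta\beta_0\in\C$ still has increasing ratios to $u$ and to $\tilde u$, since only one entry has changed. Let $u_0$ be its multiple on $\N$, and run \eqref{iter}.

If $x,y$ are positive and $x/y$ is nondecreasing, then $Kx/Ky$ is nondecreasing. Indeed, the log-concavity of $K(n)$ gives
\begin{multline*}
Kx(n+1)\,Ky(n)-Kx(n)\,Ky(n+1)\\
=\sum_{i<i'}\big[K(n+1-i')K(n-i)-K(n+1-i)K(n-i')\big]\big[x(i')y(i)-x(i)y(i')\big]\ge0 .
\end{multline*}
Since $u=Ku^p$ and $\tilde u=K\tilde u^p$, the ratios $u_k/u$ and $u_k/\tilde u$ are nondecreasing for every $k$.

We claim that some accumulation point of $\{u_k\}$ lies in $\C^0$. Otherwise $u_k\to b$, by Lemma~\ref{descent} and Step~1. On $I=\{n\le0\}$, put $z_k=u_k-u_k\circ\sigma_1$. Then $z_0$ is a positive multiple of $\beta_0$, and $z_{k+1}=P(V_kz_k)$, where
\[
P(n,n')=K(n-n')-K(n+n'-1)>0,\qquad V_k=\rho_k\sum_{i=0}^{p-1}u_k^i\,(u_k\circ\sigma_1)^{p-1-i}\to pb^{p-1}.
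\]
The limiting operator is $\mathcal M$ on $\sigma_1$-odd sequences. By Lemmas~\ref{mu} and~\ref{repel}, $z_k$ does not tend to $0$. This contradicts $u_k\to b$.

\emph{Step 3: conclusion.} Let $a'\in\C^0$ be such an accumulation point. Both $a'/u$ and $a'/\tilde u$ are nondecreasing, and $a'$ is even. So $a'/u$ is constant, and the equation forces $u=a'$. The number $\eta$ can be chosen to work for $u$ and for $a$ at the same time. Then $u=a'=a$, which proves (b).

\subsubsection{The positive 1-saddles}
Let $u$ solve \eqref{dnls}. It is strictly monotone near $\pm\infty$. Put
\[
n_1=\min\{n:u(n+1)\le u(n)\},\qquad n_2=\max\{n:u(n-1)\le u(n)\}.
\]
Define $h(n)=u(n)-u(n-1)$ for $n\le n_1$, and $h(n)=0$ otherwise. For $n\le n_1$ we have $h(n)>0$ and
\[
Hh(n)\le u(n)^p-u(n-1)^p<pu(n)^{p-1}h(n).
\]
So $\ip{Lh}h<0$. In the same way there is a negative direction supported in $\{n\ge n_2\}$. If $n_2\ge n_1+2$, the two directions are $L$-orthogonal and $\MI(u)\ge2$. Thus a positive 1-saddle has $n_2\le n_1+1$, which means that it is a pulse. By (a) and (b), it is a translate of $a$.

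A minimizer of $E$ on $\N$ exists by the usual argument: translate a minimizing sequence for $J$ so that its largest entry is at $0$, and apply the Brezis--Lieb lemma. Replacing $u$ by $|u|$ shows that every minimizer has a strict sign. A minimizer on $\N$ is a 1-saddle \cite[Section~2]{CLXY}. This proves (c). \qed

\begin{proof}[Proof of Corollary~\ref{corH}]
Take $p=2$. By Lemma~\ref{arc}(i), the unstable branch stays above the diagonal until it reaches $(b(0),b(1))$. A point of this arc on the second symmetry curve generates a $\sigma_0$-even pulse. By Theorem~\ref{main}(b) there is exactly one such pulse, and by Step~1 and Lemma~\ref{arc} the point $(a(-1),a(0))$ lies on the arc. Transversality is Theorem~\ref{main}(a), and the last assertion is Theorem~\ref{main}(b).
\end{proof}

\section{Application to the standard map}\label{s5}

\subsection{Preliminaries and main result}
Consider the equation
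\begin{equation}\label{fk}
\Delta u=W'(u),\qquad u(n)\to\pm1\quad\text{as }n\to\pm\infty .
\end{equation}
A \emph{kink} is a nondecreasing solution. Its values lie in $(-1,1)$, since a kink equal to $\pm1$ at one site would be constant by the recurrence. The energy and the linearized operator are
\[
\E(u)=\sum_n\Big[\tfrac12(u(n+1)-u(n))^2+W(u(n))\Big],\qquad L=-\Delta+W''(u).
\]
Put $q=1-u^2$, $\gamma=W''(1)$ and $G(u)=\gamma u-W'(u)$. We assume:
\begin{itemize}
\item[(W)] $W=\sum_{i\ge2}w_iq^i$ and $G'=\sum_{i\ge1}c_iq^i$, where both series are entire in $q$, all coefficients are nonnegative, and $w_2>0$.
\end{itemize}
Then $\gamma=8w_2>0$, and $G'>0$ on $(-1,1)$.

Condition (W) holds for the $\phi^4$ potential $W=w_2q^2$, for which $G'=12w_2q$. It also holds for
\[
W(u)=\kappa\pi^{-2}(1+\cos\pi u)=2\kappa\pi^{-2}\cos^2(\pi u/2).
\]
Indeed, here $G'=\pi^2W$, and
\[
\cos(\pi u/2)=q\prod_{i\ge1}\Big(1-\frac1{(2i+1)^2}+\frac q{(2i+1)^2}\Big).
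\]
For this potential, the substitution $x=\pi(1+u)$ turns \eqref{fk} into $\Delta x=\kappa\sin x$.

\begin{theorem}\label{mainK}
Under (W), equation \eqref{fk} has exactly two kinks up to translation: a $\sigma_0$-odd kink $a$ and a $\sigma_1$-odd kink $b$. Both are nondegenerate, with $\MI(a)=1$ and $\MI(b)=0$.
\end{theorem}

\begin{corollary}\label{corS}
For every $\kappa>0$, the standard map $S_\kappa$ has exactly two homoclinic orbits along which $x$ increases from $0$ to $2\pi$, and both are transversal. One of them passes through the first intersection of the unstable separatrix with the line $x=\pi$.
\end{corollary}

In this section $H=-\Delta+\gamma$ and $K=H^{-1}$. No retraction is needed, and the unit gradient step is
\begin{equation}\label{iterK}
u_{k+1}=u_k-K\E'(u_k)=KG(u_k).
\end{equation}
It preserves the pointwise order on sequences with values in $[-1,1]$.

\subsection{Invariance of the cone}
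Let $\K$ be the set of sequences $u$ with limits $\pm1$ at $\pm\infty$ such that $1-u^2\in\ell^1$ and
\[
v(n):=\tfrac12\big(u(1-n)-u(-n)\big)\quad\text{defines an element of }\C .
\]
Let $\chi_m\in\K$ correspond to $v=\beta_m$. Every $u\in\K$ is a convex combination of the $\chi_m$, and $u(0)\le0\le u(1)$. The sequence $\chi_m$ is $\sigma_j$-odd when $m\not\equiv j$. Comparing increments by means of \eqref{id1} gives
\begin{equation}\label{chi}
\chi_{m+1}-\chi_m=(-1)^m\beta_m .
\end{equation}
The following lemma is proved in Appendix~\ref{appB}.

\begin{lemma}\label{kk}
If $u,u'\in\K$, then $1-uu'\in\C$.
\end{lemma}

\begin{lemma}\label{descentK}
The iteration \eqref{iterK} preserves $\K$. If $u_0\in\K$, then every pointwise accumulation point of $\{u_k\}$ is a strictly increasing kink in $\K$.
\end{lemma}

\begin{proof}
Let $u\in\K$. Put $s=u(-n)$, $s'=u(1-n)$ and $w=s'-s$, so that $w\in\C$ as a function of $n$. By Lemma~\ref{kk}, $q=1-u^2\in\C$. We have
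\[
G(s')-G(s)=w\sum_{i\ge1}c_i\int_0^1\big[(1-\tau)q(-n)+\tau q(1-n)+\tau(1-\tau)w^2\big]^i\,d\tau .
\]
Each integral is a polynomial in $q(-n)$, $q(1-n)$ and $w^2$. It has nonnegative coefficients and is symmetric in the first two variables. By Lemma~\ref{prod}, it belongs to $\C$. The increments of $G(u)$ have total mass $G(1)-G(-1)=2\gamma$, so $G(u)/\gamma\in\K$. As in Lemma~\ref{basic}(iv), $\gamma K\chi_m$ is a convex combination of all the $\chi_{m+2i}$, with positive weights. Hence $KG(u)$ belongs to $\K$ and is strictly increasing.

Since $W''\le\gamma$ on $[-1,1]$,
\[
\E(u_{k+1})\le\E(u_k)-\tfrac12\|u_{k+1}-u_k\|_H^2 .
\]
So $\E'(u_k)=H(u_k-u_{k+1})\to0$. An accumulation point $u$ therefore solves $\Delta u=W'(u)$. It is monotone, has finite energy, and satisfies $u(0)\le0\le u(1)$. Hence it tends to $\pm1$, and it does so exponentially because $\gamma>0$. Lemma~\ref{basic}(iii) gives $u\in\K$. Finally, $u=KG(u)$ is strictly increasing.
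\end{proof}

\subsection{The aliasing inequality for kinks}
Let $u\in\K$ have increments $2v$ as above. For $\xi\ne0$, its Fourier transform is $\hat u=i\check u$, where
\[
\check u(\xi)=\frac{e^{i\xi/2}\,\overline{\hat v(\xi)}}{\sin(\xi/2)} .
\]
By Lemma~\ref{basic}(ii), $0\le\arg\check u\le\xi/2$ on $(0,\pi)$. If $u$ is $\sigma_j$-odd, then $\arg\check u=j\xi/2$. If $u$ has neither symmetry, then both inequalities are strict. We define $Du\in\ell^2$ by $\widehat{Du}=-i\xi\hat u=\xi\check u$. The next formula is proved in Appendix~\ref{appC}.

\begin{lemma}\label{S}
For $u,u'\in\K$ and $Q\in\C$,
\[
\Xi(u,u',Q):=\ip{1-uu'}{DQ}-\ip{u'Du+uDu'}Q=\frac1\pi\im\int_\Omega\check u\,\check u'\,\hat Q\ \ge0 .
\]
\end{lemma}

\begin{lemma}\label{muK}
Every kink $u\in\K$ is $\sigma_j$-odd for some $j\in\{0,1\}$. The largest eigenvalue $\mu$ of $\mathcal Mh=K(G'(u)h)$ on $\ell^2$ satisfies $\mu>1$ if $j=0$, and $\mu<1$ if $j=1$.
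\end{lemma}

\begin{proof}
For $u\in\K$, put $\A(u)=\ip{W'(u)}{Du}$. Since $W'(u)=-2u\sum_iiw_iq^{i-1}$, Lemmas~\ref{alias}, \ref{kk} and~\ref{S} give
\begin{equation}\label{AK}
\A(u)=\sum_{i\ge2}iw_i\big[\Xi(u,u,q^{i-1})+\ip{q^{i-1}}{Dq}\big]\ge2w_2\,\Xi(u,u,q)\ge0 .
\end{equation}
If $u$ is a kink, then $\A(u)=\ip{\Delta u}{Du}=0$ by Parseval's formula. So $\Xi(u,u,q)=0$, and \eqref{sector} shows that $u$ is $\sigma_j$-odd for some $j$. It follows that $q\in\C^j$.

Let $m\equiv j$, and apply \eqref{AK} to $u+\eta(\chi_m-u)\in\K$. Both sides vanish at $\eta=0$. There, the derivative of $q$ is $2(1-u\chi_m)-2q$, and the derivative of $\A$ is $\ip{L(\chi_m-u)}{Du}$. Hence
\[
\ip{L(\chi_m-u)}{Du}\ge4w_2\big[\Xi(\chi_m,u,q)+\Xi(u,u,1-u\chi_m)\big]\ge4w_2\,\Xi(\chi_m,u,q).
\]
The sequence $Du$ is $\sigma_j$-even. By \eqref{chi}, the $\sigma_j$-even part of $\chi_m-u$ is $-(-1)^j\beta_m$. Moreover, $\check\chi_m=e^{i(1-j)\xi/2}\cos^m(\xi/2)/\sin(\xi/2)$. So \eqref{edge} gives
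\begin{equation}\label{linK}
-(-1)^j\ip{L\phi}{Du}\ge\frac{4w_2}\pi\int_\Omega|\hat\phi|\,|\check u|\,|\hat q|
\end{equation}
for $\phi=\beta_m$. By additivity and Fatou's lemma, \eqref{linK} holds on the $\ell^2$ closure of $\C^j$.

The operator $\mathcal M$ is compact, is self-adjoint for $(\cdot,\cdot)_H$, and has positive entries. It preserves $\C^j$, because $G'(u)\in\C^j$. By the Perron--Frobenius theorem, $\phi=\lim_k\mu^{-k}\mathcal M^k\beta_j$ is an eigenvector for $\mu$. It lies in the closure of $\C^j$, and the right side of \eqref{linK} is positive. Now $L\phi=(1-\mu)H\phi$. Also $\ip{H\phi}{Du}>0$, because $\hat\phi$ and $\widehat{Du}$ have the same phase. Hence $(-1)^j(\mu-1)>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{mainK}}
The iteration \eqref{iterK} preserves $\sigma_j$-oddness. Starting from $\chi_1$ and $\chi_0$, we obtain from Lemma~\ref{descentK} a $\sigma_0$-odd kink $a\in\K$ and a $\sigma_1$-odd kink $b\in\K$. By Lemma~\ref{muK}, the operator $L$ at $b$ is positive definite, and $L$ at $a$ has a negative direction.

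We apply Lemma~\ref{arc} to $v=1+a$, with $g(v)=2v+W'(v-1)$ and $v^*=1$. Condition (W) shows that $g'=2+\gamma-G'(v-1)$ is strictly decreasing on $[0,1]$. By Lemma~\ref{arc}(ii) and symmetry, $L$ at $a$ is positive definite on $\{h:h(0)=0\}$. So $a$ is a nondegenerate 1-saddle.

Now let $u$ be a kink that is not a translate of $a$. By Lemma~\ref{arc}(iii), after a translation,
\[
a(n-1)<u(n)<a(n)\quad(n\le0),\qquad u(0)<0<u(1).
\]
The kink $\tilde u=-u\circ\sigma_1$ also changes sign between $0$ and $1$. Being monotone, it satisfies the same inequalities without a further translation. Since $a$ is odd, the two sets of inequalities together give $u<a$ and $\tilde u<a$ on all of $\Z$.

Choose an even $m$ such that $\chi_{m+1}$ occurs in $a$ with positive weight. For small $\eta>0$,
\[
u_0=a-\eta\beta_m=a+\eta(\chi_m-\chi_{m+1})
\]
belongs to $\K$, and $\max(u,\tilde u)\le u_0\le a$. These bounds persist under \eqref{iterK}.

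By Lemmas~\ref{descentK} and~\ref{muK}, every accumulation point of $\{u_k\}$ is $\sigma_0$-odd or $\sigma_1$-odd. A $\sigma_0$-odd sequence that is at most $a$ equals $a$. But $u_k$ cannot converge to $a$. Indeed, $z_k=a-u_k$ satisfies $z_{k+1}=K(V_kz_k)$, where $V_k>0$ is a divided difference of $G$. If $u_k\to a$, then $V_k\to G'(a)$, and Lemmas~\ref{muK} and~\ref{repel} give a contradiction.

So there is a $\sigma_1$-odd accumulation point $b'$, and $b'\ge\max(u,\tilde u)$. Reflecting $b'\ge\tilde u$ gives $b'\le u$. Hence $u=b'$. Choosing $\eta$ to work for $u$ and for $b$ at the same time, we get $u=b$. \qed

\medskip
Corollary~\ref{corS} follows by taking $W=\kappa\pi^{-2}(1+\cos\pi u)$. Its last assertion follows from Lemma~\ref{arc}(i), because $a(0)=0$ corresponds to $x=\pi$.

\section{Concluding remarks}\label{s6}
Descent on the Nehari manifold was designed to compute 1-saddles. Here it serves to carry the positivity of binomial mixtures to the solutions, and then to rule out every other pulse. Its analogue for kinks does the same for the standard map. The exponentially small quantity is never estimated, because \eqref{Theta} writes it as an integral with a sign.

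Three limitations remain. First, the results give no explicit lower bound for the splitting angle, although \eqref{lin} and \eqref{linK} reduce such a bound to lower bounds for Fourier transforms. Second, the cone is only shown to be closed under integer powers, so non-integer $p$ is not covered. Third, we say nothing about homoclinic orbits with several excursions.

\appendix

\section{Proof of Lemma~\ref{arc}}\label{appA}
Write $g'(0)=\lambda+\lambda^{-1}$ with $0<\lambda<1$. The usual linearizing parametrization of the unstable manifold gives a smooth function $U:\mathbb R\to\mathbb R$ with
\[
U(t+1)+U(t-1)=g(U(t)),\qquad \lambda^tU(t)\to1,\quad\lambda^tU'(t)\to\log(1/\lambda)\quad(t\to-\infty).
\]
The admissible sequences are exactly the sequences $U(\tau+\cdot)$ with $\tau\in\mathbb R$. Let $v=U(\tau+\cdot)$, and let $t_*\le\infty$ be the first zero of $U'$. For $t\le t_*$, define $\Gamma(U(t))=U(t+1)$. For $t<t_*$,
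\[
R(t):=\Gamma'(U(t))=\frac{U'(t+1)}{U'(t)}=g'(U(t))-\frac1{R(t-1)},\qquad R(t-1)>0 .
\]
If $t<t'<t_*$ and $U(t')\le v^*$, then
\[
R(t)-R(t')=g'(U(t))-g'(U(t'))+\frac{R(t-1)-R(t'-1)}{R(t-1)R(t'-1)} .
\]
Iterate this identity. Since $R\to\lambda^{-1}>1$ at $-\infty$, the remainder tends to $0$, and so $R(t)>R(t')$. Thus $\Gamma$ is strictly concave on the part $\mathcal I$ of its domain that lies in $(0,v^*]$.

We claim that $\tau<t_*$. Otherwise, choose $n\le0$ with $t_*\le\tau+n<t_*+1$, and put $x_*=U(t_*-1)$. Then $\Gamma'(x_*)=0$ and
\[
x_*\le v(n-1)<v(n)\le v^*,\qquad v(n-1)\in\mathcal I .
\]
So $\Gamma$ is strictly decreasing on $\mathcal I\cap[x_*,\infty)$, and $v(n)=\Gamma(v(n-1))\le\Gamma(x_*)=U(t_*)$. Hence $v(n)\in\mathcal I$, and $v(n)=U(t)$ for some $t\le t_*$. Since $U(t-1)\le x_*\le v(n-1)$, we obtain
\[
v(n+1)=g(v(n))-v(n-1)\le g(U(t))-U(t-1)=\Gamma(v(n))<\Gamma(v(n-1))=v(n).
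\]
This contradicts the hypothesis on $v$. The claim follows, and with it (i).

The sequence $\phi(n)=U'(\tau+n)$ solves the linearized equation and is positive for $n\le0$. If $h$ has finite support in $\{n\le-1\}$, then summation by parts gives
\[
\ip{(-\Delta+g'(v)-2)h}h=\sum_{n\le-1}\phi(n)\phi(n+1)\Big(\frac{h(n+1)}{\phi(n+1)}-\frac{h(n)}{\phi(n)}\Big)^2 .
\]
For $h\in\ell^2$ supported in $\{n\le-1\}$, Fatou's lemma gives the same formula with $\ge$ in place of equality. The right side vanishes only if $h=0$. This proves (ii).

For (iii), choose $l$ such that $u(l+\cdot)=U(\tau'+\cdot)$ with $\tau-1<\tau'<\tau$. The first inequalities hold because $U$ is increasing on $(-\infty,\tau]$. By strict concavity,
\[
u(l+1)=\Gamma(u(l))>\min\{\Gamma(v(-1)),\Gamma(v(0))\}=v(0).\tag*{\qed}
\]

\section{Proof of Lemma~\ref{kk}}\label{appB}
We have $1-uu'\in\ell^1$, and $1-uu'$ is a convex combination of the nonnegative sequences $1-\chi_m\chi_{m'}$. So it suffices to show that $Q=1-\chi_m\chi_{m'}\in\C$.

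The sequence $Q$ has finite support, so $Q=\sum\alpha_i\beta_i$ with real coefficients. Its $\sigma_j$-odd part is $\sum_{i\not\equiv j}\alpha_i\psi_i$, and the $\psi_i$ are linearly independent. It therefore suffices to show, for $j=0$ and $j=1$, that this odd part is a finite nonnegative combination of the $\psi_i$ with $i\not\equiv j$.

If $m\not\equiv j$, then $\chi_m$ is $\sigma_j$-odd. If $m\equiv j$, then by \eqref{chi} its odd part is $\chi_{m+1}$ and its even part is $-(-1)^j\beta_m$. Hence the $\sigma_j$-odd part of $Q$ is a sum of at most two terms of the form
\[
(-1)^j\chi_r\beta_s,\qquad r\not\equiv j,\quad s\equiv j .
\]
By \eqref{chi} and \eqref{psi}, $\chi_r-\chi_{r+2}=y_j\beta_{r+1}/(r+1)$. Also $\chi_r\to0$ pointwise as $r\to\infty$. Therefore
\[
(-1)^j\chi_r\beta_s=(-1)^jy_j\,w,\qquad w=\sum_{i\ge0}\frac{\beta_{r+1+2i}\,\beta_s}{r+1+2i}.
\]
The series converges by \eqref{hatb}. By Lemmas~\ref{basic}(ii) and~\ref{prod}, its terms lie in the closed cone $\C_{\le s}\cap\C^j$, and so does $w$. Finally, for $M\equiv j$, the sequence $(-1)^jy_j\beta_M$ equals $M\psi_{M-1}$ if $M\ge1$ and vanishes if $M=0$. \qed

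\section{Proof of Lemma~\ref{S}}\label{appC}
For $0<\eta<1$, let $e_\eta(n)=e^{-\eta|n-1/2|}$. We have $u-\chi_0\in\ell^1$ and
\[
\widehat{e_\eta\chi_0}(\xi)=2ie^{i\xi/2}\,\frac{\sin(\xi/2)\cosh(\eta/2)}{\cosh\eta-\cos\xi}.
\]
Hence $\widehat{e_\eta u}\to i\check u$ for $\xi\neq0$, and $|\widehat{e_\eta u}|\le C/|\xi|$ uniformly in $\eta$. In particular, $D(e_\eta u)\to Du$ in $\ell^2$. The same holds for $u'$.

Apply \eqref{Theta} to $e_\eta u$, $e_\eta u'$ and $Q$. On $\Omega$ we have $\xi_1+\xi_2>\pi$, so $1/(\xi_1\xi_2)$ is integrable. By dominated convergence, the right side of \eqref{Theta} tends to $-\pi^{-1}\im\int_\Omega\check u\,\check u'\,\hat Q$.

On the left side, the first two terms tend to $\ip{u'Du+uDu'}Q$. The third term is
\[
\ip{DQ}{e_\eta^2}-\ip{DQ}{e_\eta^2(1-uu')} .
\]
Here $\ip{DQ}{e_\eta^2}\to0$, because $\widehat{e_\eta^2}$ is bounded in $L^1$ and concentrates at $\xi=0$, where the bounded function $\xi\hat Q(\xi)$ is continuous and vanishes. So the left side tends to $-\Xi(u,u',Q)$. This proves the formula, and the sign follows from \eqref{sector}. \qed

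\end{document}
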